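# Sharp thresholds for random Vietoris–Rips complexes and bodies of constant width

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Bobrowski's conjecture that homological connectivity of the random Vietoris–Rips complex on a $d$-dimensional torus has sharp thresholds $nr^d\sim C_k\log n$, with $C_1<\dots<C_d$. We obtain a sharp threshold in every degree, on every closed Riemannian manifold, with integer or field coefficients. We also find the sharp threshold for recovering the homotopy type of a compact manifold, with or without boundary. On a closed manifold it is determined by the least volume of a body of constant width. For uniform samples on a surface of area one it is $nr^2\sim\frac{2}{\pi-\sqrt3}\log n$.

## 1. Introduction

The Vietoris–Rips complex $\mathcal R(Y,r)$ of a metric space $Y$ has as simplices the finite subsets of diameter at most $r$. For random $Y$, it is the clique complex of a random geometric graph.

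Throughout, $M$ is a compact connected smooth Riemannian manifold of dimension $d\ge2$, possibly with boundary. Distances are measured in a metric $\rho$ that induces its topology and whose ratio to geodesic distance tends uniformly to $1$ at small scales. Examples are geodesic distance and, for a submanifold or smooth domain in Euclidean space, Euclidean distance.

Let $f$ be a continuous positive probability density on $M$. The sample $Y_n$ is either $n$ independent points with density $f$ or a Poisson process with intensity $nf$. "Whp" means with probability tending to $1$. Homology has coefficients in $\mathbb Z$ or a fixed field, and $\beta_k$ is the least number of generators of $\tilde H_k$.

### Previous results

Penrose [14] found the sharp threshold for connectivity. In higher degrees, Kahle [8] proved that for uniform samples of a smooth convex body, $\mathcal R(Y_n,r)$ is whp $k$-connected once $nr^d\ge C\log n$, where $C$ depends on $k$. Müller and Stehlík [13] proved contractibility for convex bodies, and homotopy equivalence for smooth domains, with a sufficiently large unspecified $C$. There are also deterministic density criteria [2, 9, 15, 16]. For example, the planar criterion of Wang and Zhou [15] corresponds to $C=(3+\sqrt3)^2/4\pi\approx1.78$.

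Iyer and Yogeshwaran [6] found the sharp thresholds for the disappearance of isolated faces. For Čech complexes, sharp homological thresholds are due to Bobrowski and Weinberger [4] and Bobrowski [3]. Their Morse theory does not apply to Rips complexes. Bobrowski [3, §9] conjectured that the Rips complex also has sharp thresholds for homological connectivity, of the form $C_k\log n$ with $C_1<\dots<C_d$. To my knowledge, no such threshold was known for any $k\ge1$ and $d\ge2$.

### New results

Write $|A|$ for Lebesgue measure. Define
$$c_k=c_{k,d}=\inf\{|A|:\ A\subset\mathbb R^d\text{ bounded Borel},\ \tilde H_k(\mathcal R(\mathbb R^d\setminus A,1))\ne0\}.$$
Let $V_d>0$ be the least volume of a body of constant width $1$ in $\mathbb R^d$.

**Theorem 1.** Suppose $\partial M=\emptyset$. Fix $k\ge0$ and put $C_k=1/(c_k\min f)$. There is $r_0>0$ such that for each $\varepsilon\in(0,1)$ there is $\gamma>0$ for which, whp:

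1. $H_k(\mathcal R(Y_n,r))\cong H_k(M)$ for all $r\le r_0$ with $nr^d\ge(1+\varepsilon)C_k\log n$;
2. $\beta_k(\mathcal R(Y_n,r))\ge n^\gamma$ for all $r$ with $1\le nr^d\le(1-\varepsilon)C_k\log n$.

**Theorem 2.** We have
$$\infty>c_0>c_1>\dots>c_d\ge c_{d+1}\ge\cdots,\qquad \lim_{k\to\infty}c_k=V_d.$$
For $d=2$, we have $c_1\le\pi/3$, and $c_k=(\pi-\sqrt3)/2$ for every $k\ge2$.

Theorems 1 and 2 prove Bobrowski's conjecture.

Let $\mathbb H\subset\mathbb R^d$ be a closed half-space with $0\in\partial\mathbb H$. Let $W_d$ be the infimum of the volumes of the inclusion-maximal subsets of $\mathbb H$ of diameter at most $1$.

**Theorem 3.** Put
$$\Lambda=\max\left\{\frac1{V_d\min_Mf},\ \frac{1-1/d}{W_d\min_{\partial M}f}\right\},$$
omitting the second term if $\partial M=\emptyset$. There is $r_0>0$ such that for each $\varepsilon\in(0,1)$, whp:

1. $\mathcal R(Y_n,r)\simeq M$ for all $r\le r_0$ with $nr^d\ge(1+\varepsilon)\Lambda\log n$;
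2. $\mathcal R(Y_n,r)\not\simeq M$ for all $r$ with $nr^d\le(1-\varepsilon)\Lambda\log n$.

If $d=2$ and $f$ is constant, then $\Lambda=2\operatorname{area}(M)/(\pi-\sqrt3)\approx1.419\operatorname{area}(M)$.

Two consequences are worth noting.

* **Isolated faces do not determine the threshold.** On the unit flat $2$-torus, take $f=1$ and $nr^2=0.9\log n$. The common neighbourhood of an edge has area at least $(2\pi/3-\sqrt3/2)r^2>1.22r^2$. By a first moment bound, whp every edge lies in a triangle. Yet $\beta_1\ge n^\gamma$, because $0.9<3/\pi\le C_1$.
* **Rips complexes need exponentially more points than Čech complexes.** Let $\omega_d$ be the volume of the unit ball. On the torus, the Čech complex with the same $1$-skeleton has threshold constant $2^d/\omega_d$ [4]. By [1], $V_d\le0.9^d\omega_d/2^d$ for large $d$.

The thresholds are determined to first order. Apart from the planar values above, the constants are given variationally. Computing $V_d$ for $d\ge3$ is the Blaschke–Lebesgue problem.

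### Method

We adapt the two ideas in Kahle's paper on random clique complexes [7]. The first, which builds on Meshulam [11], is that common neighbours force topology to vanish. The second is that an octahedral sphere is a retract when one of its facets has no common neighbour.

In Euclidean space, the common neighbourhood of a clique contains a body of constant width. Minkowski averaging lets us choose common neighbours continuously, and this makes the two bounds meet.

## 2. Preliminaries

Balls $B(x,s)$ are closed. For $S\subset\mathbb R^d$, put $N_s(S)=\bigcap_{x\in S}B(x,s)$, with $N_s(\emptyset)=\mathbb R^d$. Complexes contain the empty face and cycles are reduced. In particular, $\tilde H_{-1}$ is nonzero exactly when there are no vertices.

A *body* means a convex body of constant width, of width $1$ unless stated otherwise. We use the following classical facts [10].

* Every set of diameter at most $w$ lies in a body of width $w$. These bodies are exactly the maximal sets of diameter at most $w$.
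* The support function of a body satisfies $h_K(\theta)+h_K(-\theta)=1$ for unit vectors $\theta$. Hence Minkowski convex combinations of bodies are bodies.
* The support point $x_K(\theta)$ of a body is unique and continuous in $\theta$, and $x_K(\theta)-x_K(-\theta)=\theta$.
* (Jung) A compact set of diameter at most $w$ lies in a ball of radius $w\sqrt{d/(2d+2)}<w/\sqrt2$ centred in its convex hull. We call the centre a *Jung centre*.
* (Blaschke–Lebesgue) $V_2=(\pi-\sqrt3)/2$, attained by the Reuleaux triangle.

We also have $W_d\ge V_d/2$. Indeed, let $C$ be maximal in $\mathbb H$ and let $K\supset C$ be a body. Folding $\mathbb R^d$ onto $\mathbb H$ is $1$-Lipschitz and fixes $C$. By maximality it maps $K$ onto $C$, so $|C|\ge|K|/2$. This proves the last sentence of Theorem 3.

**Shrinking.** If $\Omega$ is convex and $s<t$, every cycle of $\mathcal R(\Omega,s)$ bounds in $\mathcal R(\Omega,t)$. To see this, shrink its vertex set to a point by homotheties, in steps small enough that consecutive maps are contiguous.

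Two maps into a finite complex are homotopic if at each point their supports lie in a common simplex. We combine this with the following construction.

**Lemma 4.** For a finite complex $X$, there are a map $g:|X|\to|X|$ and a continuous partition of unity $(\lambda_\sigma)$, indexed by the nonempty faces, such that the faces with $\lambda_\sigma(x)>0$ form a chain and satisfy
$$\operatorname{supp}g(x)\subset\sigma\subset\operatorname{supp}x.$$
In particular, $g$ is homotopic to the identity on every subcomplex.

*Proof.* Let $a>0$ be smaller than the reciprocal of the number of vertices. Give $g(x)$ barycentric coordinates proportional to $(x_v-a)_+$. Let $\lambda_\sigma(x)$ be the proportion of $t\in[0,a]$ for which $\{v:x_v>t\}=\sigma$. ∎

**Charts.** Fix $\eta\in(0,1)$ and $L\ge20$. By an arbitrarily small uniform perturbation, make the Riemannian metric a product near $\partial M$. Small balls of the new metric are geodesically convex. Using its exponential map, put $e_p(x)=\exp_p(rx)$.

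For all small $r$, uniformly in $p$, this gives a chart $e_p:D_p\to M$. Here $D_p=\Omega_p\cap B(0,L)\subset T_pM$, and $\Omega_p$ is the whole space or a half-space containing $0$. The charts have these properties:

* $e_p$ multiplies distances by $r$ up to a factor $(1+\eta)^{\pm1}$, and volumes by $r^d$ up to $(1+\eta)^{\pm d}$. On $M$ we use $\rho$ and the original volume.
* The image contains the $\rho$-ball of radius $Lr/2$ about $p$.
* $D_p$ and $e_p$ vary continuously with $p$.
* If $p\in\partial M$, then $0\in\partial\Omega_p$. If $\rho(p,\partial M)>2Lr$, then $D_p=B(0,L)$.

In part 1 of Theorems 1 and 3, we may let $r_0$ depend on $\varepsilon$. For large $n$, the radii between $r_0(\varepsilon)$ and $r_0(1/2)$ are covered by the case $\varepsilon=1/2$.

## 3. Common neighbours determine the homotopy type

**Proposition 5.** Fix $\delta\in(0,1/10)$, and let $r$ be sufficiently small in terms of $M,\rho,\delta$. Let $Y\subset M$ be finite. Suppose every subset of $M$ of diameter at most $(1+\delta)r$ lies in a ball of radius $(1-\delta)r$ centred in $Y$. Then $X=\mathcal R(Y,r)$ is homotopy equivalent to $M$.

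*Proof.* Use charts with $\eta=\delta/4$ and $L=20$. Put $w=1+\delta/2$ and $w'=1-\delta/2$. Let $\mathcal S$ be the space of pairs $(p,S)$, where $S\subset D_p$ is compact, meets $B(0,2)$, and has diameter at most $w$. Give it the Hausdorff topology from $TM$.

*Step 1: continuous completion.* We use a greedy version of the classical completion procedures; compare [12].

The compact convex set $P(p,S)=N_w(S)\cap D_p$ lies in $B(0,4)$ and depends continuously on $(p,S)$. Upper semicontinuity is immediate. For lower semicontinuity, note that a Jung centre of $S$ lies in $D_p$ and satisfies the inequalities defining $N_w(S)$ strictly. Points satisfying them strictly are therefore dense in $P(p,S)$, and each is close to $P(p',S')$ when $(p',S')$ is close to $(p,S)$.

Write $Y=\{y_1,\dots,y_m\}$. Choose continuous vector fields $a_i$ with $a_i(p)=e_p^{-1}(y_i)$ whenever this is defined and has norm at most $10$. Starting from $S_0=S$, obtain $S_i$ by adding to $S_{i-1}$ the point of $P(p,S_{i-1})$ nearest to $a_i(p)$. Put $S^*=S_m$.

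The map $(p,S)\mapsto(p,S^*)$ is a continuous self-map of $\mathcal S$. Since $P(p,S^*)\subset P(p,S_{i-1})$ for each $i$,
$$a\in P(p,S^*)\text{ and }e_p(a)\in Y\quad\Longrightarrow\quad a\in S^*.\tag{1}$$

*Step 2: choosing common neighbours.* Give $y=e_p(a)\in Y$ the weight
$$\Big(w'-\max_{s\in S^*}|a-s|\Big)_+,$$
and give points outside the chart weight $0$. The weights are continuous on $\mathcal S$. The hypothesis, applied to $e_p(S^*)$, shows that some weight is positive, because $(1+\eta)w\le1+\delta$ and $(1+\eta)(1-\delta)<w'$.

By (1), in the chart, the points of positive weight are within $w'$ of each other and of all of $S$. Since $(1+\eta)w'\le1$, normalising the weights defines a continuous map $\Phi:\mathcal S\to|X|$. Every vertex of $\operatorname{supp}\Phi(p,S)$ is within $r$ of every point of $e_p(S)$.

*Step 3: the equivalence.* Following Hausmann [5], order $Y$ and define $\pi:|X|\to M$ by iterated geodesic coning. By convexity of small balls, $\sigma\subset e_{\pi(x)}(D_{\pi(x)}\cap B(0,2))$ whenever $x\in|\sigma|$.

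Put $\psi(p)=\Phi(p,\{0\})$. The map $\pi\psi$ moves points by $O(r)$, so it is homotopic to the identity along geodesics.

For $x\in|X|$ and $p=\pi(x)$, form the Minkowski average
$$S(x)=\sum_\sigma\lambda_\sigma(x)\,e_p^{-1}(\sigma).$$
Then $(p,S(x))$ lies in $\mathcal S$ and depends continuously on $x$. Lemma 4 gives $\operatorname{supp}g(x)\subset e_p(S(x))$. So the supports of $g(x)$ and $\Phi(p,S(x))$ together form a clique. Hence the identity is homotopic to $x\mapsto\Phi(\pi(x),S(x))$. Finally, $\Phi(\pi(x),tS(x))$, for $0\le t\le1$, is a homotopy between this map and $\psi\pi$. ∎

By Jung's theorem, the hypothesis holds with $\delta=1/20$ for every sufficiently dense $Y$.

*Proof of Theorem 3(1).* Let $\Omega$ be $\mathbb R^d$ or a half-space, and let $S\subset\Omega$ be nonempty and compact, of diameter at most $w$. The set $N_w(S)\cap\Omega$ contains a maximal subset of $\Omega$ of diameter at most $w$. Its volume is therefore at least $V_dw^d$ or $W_dw^d$, respectively. A homothety of ratio $1-\mu$ about a Jung centre gives
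$$|N_{(1-\mu/4)w}(S)\cap\Omega|\ge(1-\mu)^d\,|N_w(S)\cap\Omega|\qquad(0<\mu<1).\tag{2}$$

Fix a small $\delta$. For a small $r$ with $nr^d\ge(1+\varepsilon)\Lambda\log n$, take a maximal $\delta r$-separated subset of $M$. It has $O(r^{-d})=O(n)$ nonempty subsets $S$ of diameter at most $(1+5\delta)r$. Only $O(r^{1-d})=O(n^{1-1/d})$ of them come within $40r$ of $\partial M$.

By (2) and charts with $\eta=\delta$, the points within $(1-2\delta)r$ of all of $S$ have volume at least $(1-O(\delta))V_dr^d$. For the sets near $\partial M$, the same holds with $W_d$ in place of $V_d$. If $\delta$ and then $r_0$ are small enough, the probability that $Y_n$ misses one of these regions is at most
$$O(n)\,n^{-(1+\varepsilon/2)}+O(n^{1-1/d})\,n^{-(1+\varepsilon/2)(1-1/d)}=O(n^{-\varepsilon/4}).$$

Suppose $Y_n$ meets all these regions. Rounding an arbitrary set to the net then verifies the hypothesis of Proposition 5 at every scale in $[r,(1+\delta)r]$. A union bound over $O(\log n)$ such intervals finishes the proof. ∎

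## 4. Obstacles and lower bounds

Let $\Omega\in\{\mathbb R^d,\mathbb H\}$. A *$k$-obstacle in $\Omega$* is a bounded Borel set $A\subset\Omega$ such that
$$\tilde H_k(\mathcal R(\Omega\setminus A,s))\to\tilde H_k(\mathcal R(\Omega\setminus A,t))$$
is nonzero for some $0<s<1<t$. Let $p_k$ be the infimum of the volumes of $k$-obstacles in $\mathbb R^d$. Clearly $c_k\le p_k$. We prove equality in Section 6.

**Lemma 6.** Let $C$ be a maximal subset of $\Omega$ of diameter at most $1$. Let $E$ be the set of endpoints of unit segments in $C$.

1. $C=N_1(E)\cap\Omega$.
2. For any $u_0,\dots,u_k\in E$, not necessarily distinct, and any $\varepsilon>0$, there is a $k$-obstacle in $\Omega$ of volume at most $|N_1(\{u_0,\dots,u_k\})\cap\Omega|+\varepsilon$.

*Proof.* (1) By maximality, $C=N_1(C)\cap\Omega$. Let $z\in\Omega\setminus C$, and let $c$ be a Jung centre of $C$. Some point $v$ strictly between $c$ and $z$ has $\max_{u\in C}|v-u|=1$. Then $v\in C$, so a maximising $u$ lies in $E$. Since $|c-u|<1$, convexity gives $|z-u|>1$.

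(2) Choose $v_i\in C$ with $|u_i-v_i|=1$, and a body $K\supset C$. Then $u_i$ and $v_i$ are the support points of $K$ in the directions $\pm(u_i-v_i)$. Choose unit vectors $\theta_i$ close to $u_i-v_i$, no two equal or opposite. For small $\mu>0$, consider the points
$$(1-\mu)x_K(\pm\theta_i)\pm\mu\theta_i/2.$$
The two points with the same index are at distance $1$. All other distances are less than $1$.

After a slight dilation and translation, we obtain points $U_i,V_i\in\Omega$, arbitrarily close to $u_i,v_i$. For some $s<1<t$, with $t$ arbitrarily close to $1$, we have $|U_i-V_i|>t$, while all other distances are at most $s$. At both scales, these points span an octahedral $k$-sphere.

Put $U=\{U_0,\dots,U_k\}$ and $A=(N_t(U)\cap\Omega)\setminus U$. The octahedron's vertices lie in $\Omega\setminus A$. As in [7], fix these vertices, and send every other $z\in\Omega\setminus A$ to some $V_i$ with $|z-U_i|>t$. No edge maps onto a pair $\{U_i,V_i\}$. So this is a simplicial retraction of $\mathcal R(\Omega\setminus A,t)$ onto the sphere, and $A$ is an obstacle.

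The volume bound follows because $N_a(\{u_0,\dots,u_k\})$ decreases to $N_1(\{u_0,\dots,u_k\})$ as $a\downarrow1$. ∎

In particular, each $p_k$ is finite. Letting the $u_i$ run through a dense sequence in $E$ gives
$$\limsup_{k\to\infty}p_k\le V_d.\tag{3}$$
It also gives obstacles in $\mathbb H$ of volume less than $W_d+\varepsilon$, for any $\varepsilon>0$. Taking the three vertices of a Reuleaux triangle, with repetitions, gives
$$p_k\le V_2\qquad(d=2,\ k\ge2).\tag{4}$$

**Proposition 7.** Let $A$ be a $k$-obstacle in $\Omega$. If $\Omega=\mathbb R^d$, put $m=d$ and $f_*=\min_Mf$. If $\Omega=\mathbb H$, assume $\partial M\ne\emptyset$, and put $m=d-1$ and $f_*=\min_{\partial M}f$. Suppose $a>0$ and $af_*|A|<m/d$. Then, for some $\gamma>0$, whp
$$\beta_k(\mathcal R(Y_n,r))\ge n^\gamma\quad\text{whenever }1\le nr^d\le a\log n.$$

*Proof.* Put $Z=\Omega\setminus A$. Take $s<1<t$ and a cycle $z$ of $\mathcal R(Z,s)$ that does not bound in $\mathcal R(Z,t)$. Let $F$ be its vertex set. After increasing $s$ slightly, shrinking gives $z=\partial b$ in $\mathcal R(\Omega,s)$.

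Choose $L\ge20$ so that $B(0,L/8)$ contains $A$ and the vertices of $b$. Choose $\eta$ so small that the balls $B(v,\eta)$, $v\in F$, are disjoint, and
$$(1+\eta)(s+2\eta)\le1,\qquad(1+\eta)^2+2\eta\le t,\qquad(1+\eta)^{d+1}af_*|A|<m/d.$$
Fix $r$ in the given range and put $r^+=(1+\eta)r$. We treat all $r'\in[r,r^+]$ together.

*Many copies of the obstacle occur.* There are at least a constant times $r^{-m}$ charts $e_i:\Omega\cap B(0,L)\to M$ whose images are more than $2r^+$ apart and lie where $f\le(1+\eta)f_*$. Call $i$ *good* if $Y_n$ meets $e_i(B(v,\eta)\cap\Omega)$ for each $v\in F$ and misses
$$A_i=e_i\Big(A\setminus\bigcup_{v\in F}B(v,\eta)\Big).$$
In the Poisson model these events are independent. Since $nr^d\ge1$, each has probability at least a constant times $\exp(-(1+\eta)^{d+1}f_*|A|nr^d)$.

The number $J$ of good indices thus has mean at least $n^{2\gamma}$, for a fixed $\gamma>0$. By Chernoff's bound, $J\ge n^{2\gamma}/2$ except with probability $\exp(-n^{2\gamma}/8)$. Conditioning on exactly $n$ points costs a factor $O(\sqrt n)$. So in both models we can take a union bound over the $O(\log\log n)$ intervals of radii needed.

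*The copies give many generators.* For good $i$, replace each $v\in F$ by a sample point in $e_i(B(v,\eta)\cap\Omega)$, and replace every other vertex $v$ of $b$ by $e_i(v)$. This gives a cycle $z_i$ of $\mathcal R(Y_n,r)$ and a chain $b_i$ of $\mathcal R(M,r)$ with $\partial b_i=z_i$.

Let $Y^+\supset Y_n$ be finite, contain the vertices of all the $b_i$, and be dense enough that $X^+=\mathcal R(Y^+,r^+)\simeq M$ by Proposition 5. Obtain $X^-$ by deleting the vertices in the good sets $A_i$. Then $\mathcal R(Y_n,r')\subset X^-$.

Each simplex of $X^+$ not in $X^-$ lies in exactly one good chart. Thus
$$H_{k+1}(X^+,X^-)=\bigoplus_{i\text{ good}}H_{k+1}(X_i^+,X_i^-),$$
where $X_i^\pm$ are the subcomplexes induced on the $i$th chart.

Apply $e_i^{-1}$ and collapse each $B(v,\eta)$ to $v$. This gives a simplicial map $X_i^-\to\mathcal R(Z,t)$ sending $z_i$ to $z$. Hence the submodule $\Gamma\subset H_{k+1}(X^+,X^-)$ generated by the $[b_i]$ surjects onto $\langle[z]\rangle^J$. So $\Gamma$ needs at least $J$ generators.

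The kernel of the boundary map $\Gamma\to\tilde H_k(X^-)$ is a subquotient of $H_{k+1}(M)$. Its image is generated by the $[z_i]$, so it is a subquotient of $\tilde H_k(\mathcal R(Y_n,r'))$. Over $\mathbb Z$ or a field, passing to a subquotient does not increase the number of generators. Therefore $\beta_k(\mathcal R(Y_n,r'))\ge J-\beta_{k+1}(M)\ge n^\gamma$ for large $n$. ∎

*Proof of Theorem 3(2).* For $nr^d\ge1$, apply Proposition 7 to an obstacle of volume at most slightly above $V_d$ or $W_d$, according to which term attains $\Lambda$. Applied to a $0$-obstacle, the proposition also shows that the complex is whp disconnected at $r=n^{-1/d}$. It is then disconnected at every smaller radius. ∎

## 5. Comparing the constants

For $0<\kappa\le1/2$, call a finite set $\sigma$ of diameter at most $1$ *$\kappa$-loose* if $N_{1-\kappa}(\sigma)$ contains two points at distance $1$. Subsets of $\kappa$-loose sets are $\kappa$-loose. We need two examples.

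* If $\operatorname{diam}\sigma\le1-2\kappa$, then $\sigma$ is $\kappa$-loose. Take a diameter of a body of width $1-2\kappa$ containing $\sigma$, and extend it by $\kappa$ at both ends.
* If $\#\sigma\le d$, then $\sigma$ is $\frac1{10}$-loose. Let $c$ be a Jung centre, and let $\nu$ be a unit normal to a hyperplane containing $\sigma$. The points $c\pm\nu/2$ are within $\sqrt3/2$ of all of $\sigma$.

**Lemma 8.** Let $A\subset\mathbb R^d$ be Borel, let $Z=\mathbb R^d\setminus A$, and let $z$ be a $k$-cycle of $\mathcal R(Z,1)$. Then $z$ bounds in $\mathcal R(Z,1)$ in either of these cases:

1. $|A|<V_d$;
2. the simplices of $z$ are $\kappa$-loose, and $|A\setminus K|<\eta$ for some body $K$. Here $\eta>0$ depends only on $d,k,\kappa$.

*Proof.* Let $\Sigma$ be the complex generated by the simplices of $z$. By shrinking, $z$ bounds in a finite complex $\Sigma'$ of dimension at most $k+1$, with $\Sigma\subset\Sigma'\subset\mathcal R(\mathbb R^d,2)$.

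For each nonempty $\sigma\in\Sigma'$, choose a body $K_\sigma$. Require it to contain $\sigma$ if $\sigma\in\Sigma$, and to contain some vertex of $\sigma$ otherwise. Using Lemma 4, define the bodies
$$K(x)=\sum_\sigma\lambda_\sigma(x)K_\sigma\qquad(x\in|\Sigma'|).$$

Suppose $Z$ meets the interior of every $K(x)$. By compactness, so does some finite $Z_0\subset Z$. Weight each $y\in Z_0$ by its distance to the complement of $K(x)$, and normalise. This defines a continuous map $\Phi:|\Sigma'|\to|\mathcal R(Z,1)|$. For $x\in|\Sigma|$, the supports of both $g(x)$ and $\Phi(x)$ lie in $K(x)$. So $\Phi$ restricted to $|\Sigma|$ is homotopic to the inclusion, and $z$ bounds. This proves case 1.

For case 2, it suffices to choose the $K_\sigma$ so that $|K(x)\setminus K|\ge\eta$ for all $x$.

Put $m=2^{k+2}$. Let $\sigma$ be $\kappa$-loose, with $c\pm\nu/2\in N_{1-\kappa}(\sigma)$ and $|\nu|=1$. Take distinct unit vectors $\theta_1,\dots,\theta_m$ within $\kappa/2$ of $\nu$, forming a rotated copy of a fixed configuration. There is $\alpha=\alpha(d,k,\kappa)>0$ such that, for every $a\in[-\alpha,\alpha]^m$, the set
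$$\sigma\cup\{c+(a_i\pm\tfrac12)\theta_i:1\le i\le m\}$$
has diameter $1$. Any body containing it has support function equal to $\langle c,\theta_i\rangle+a_i+\frac12$ at $\theta_i$.

Thus the support functions of bodies containing $\sigma$, evaluated at the $\theta_i$, fill a cube of half-side $\alpha$ in $\mathbb R^m$. Given a proper subspace of $\mathbb R^m$, some point of this cube is at sup-distance at least $\alpha$ from it. To see this, use an annihilating functional of $\ell^1$-norm $1$.

Single points are $\kappa$-loose. We can therefore choose the $K_\sigma$, in order of increasing size, so that
$$\operatorname{dist}_\infty\big(h_{K_\sigma},\ \operatorname{span}\{h_K,\ h_{K_\tau}:\emptyset\ne\tau\subsetneq\sigma\}\big)\ge\alpha,\tag{5}$$
since each span has dimension less than $m$.

Fix $x$. Let $\sigma_1\subsetneq\dots\subsetneq\sigma_j$ be its chain, with weights $\lambda_1,\dots,\lambda_j$, where $j\le k+2$. All the $K_{\sigma_i}$ lie in one ball of radius $3$. If this ball misses $K$, then $|K(x)\setminus K|\ge V_d$.

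Otherwise $\|h_{K_{\sigma_i}}-h_K\|_\infty\le7$ for each $i$. Put $\Delta=\|h_{K(x)}-h_K\|_\infty$. By (5),
$$\alpha\lambda_i\le\Delta+7\sum_{l>i}\lambda_l.$$
Downward induction on $i$, together with $\sum\lambda_i=1$, gives $\Delta\ge\Delta_0$ for some $\Delta_0=\Delta_0(d,k,\kappa)\in(0,1)$.

The function $h_{K(x)}-h_K$ is odd, so it is at least $\Delta_0$ in some direction $\theta$. Shrink $K(x)$ with ratio $\Delta_0$ about its support point in direction $\theta$. The resulting set lies in $K(x)$, and its interior misses $K$. So $\eta=\Delta_0^dV_d$ works. ∎

**Proposition 9.** We have $V_d\le p_{k+1}\le p_k$ for all $k\ge0$, and $p_{k+1}<p_k$ for $k<d$.

*Proof.* The lower bound is Lemma 8(1).

Let $A$ be a $k$-obstacle and $Z=\mathbb R^d\setminus A$. Let $z$ be a cycle of $\mathcal R(Z,s_0)$ that does not bound at scale $t_0$, where $s_0<1<t_0\le2$. Put $\kappa=1/10$ if $k<d$, and $\kappa=(1-s_0)/2$ otherwise. The simplices of $z$, and all their shrunken copies, are $\kappa$-loose.

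We construct a $(k+1)$-obstacle of volume at most $|A|-\eta'$, where $\eta'>0$ depends only on $d,k,\kappa$. This suffices, because for $k<d$ the gain $\eta'$ is independent of $A$.

Take $\eta$ from Lemma 8, and choose $\delta>0$ with $\omega_d((1+2\delta)^d-1)<\eta/2$. Cover $A$ by finitely many closed grid cubes of diameter $\delta$. Let $m_0$ be the number of grid cubes within distance $2$ of a given one. Put $\eta'=\eta/(2m_0+2)$.

For a subfamily $\mathcal T$ of the cover, let $D(\mathcal T)$ be the infimum of the scales $u\ge s_0$ at which $z$ bounds in $\mathcal R(Z\cup\bigcup\mathcal T,u)$. Choose $s\in(1,t_0)$ different from these finitely many numbers. Since $D(\emptyset)>s$, there is a maximal $\mathcal T$ with $D(\mathcal T)>s$.

Put $Z'=Z\cup\bigcup\mathcal T$ and $A'=\mathbb R^d\setminus Z'$. Let $\mathcal Q$ be the family of remaining cubes. They cover $A'$. Adding any one of them to $Z'$ makes $z$ bound at a scale below $s$.

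For $Q\in\mathcal Q$, let $Q^{\rm far}$ be the union of the cubes of $\mathcal Q$ at distance greater than $s$ from $Q$. We claim that
$$|A'\cap Q^{\rm far}|\ge\eta'\quad\text{for some }Q\in\mathcal Q.\tag{6}$$
Suppose not. The cubes $Q\in\mathcal Q$ with $|A'\cap Q|\ge\eta'$ are then pairwise within distance $s$. So they lie in a body of width $s(1+2\delta)$. The rest of $A'$ has volume at most $(m_0+1)\eta'=\eta/2$, as we see by splitting the cubes into those near to and far from one fixed cube.

By the choice of $\delta$, it follows that $|s^{-1}A'\setminus K|<\eta$ for some body $K$. Lemma 8(2) shows that $z$ bounds in $\mathcal R(Z',s)$. This contradiction proves (6).

Take $Q$ as in (6), and put $Z''=Z'\cup Q\cup Q^{\rm far}$. For $u$ near $s$,
$$\mathcal R(Z'',u)=\mathcal R(Z'\cup Q,u)\cup\mathcal R(Z'\cup Q^{\rm far},u),$$
and the two pieces intersect in $\mathcal R(Z',u)$.

At a scale slightly below $s$, the cycle $z$ bounds in both pieces. The difference of two fillings is a $(k+1)$-cycle. At a scale slightly above $s$, its Mayer–Vietoris boundary is $[z]\ne0$. Hence $s^{-1}(\mathbb R^d\setminus Z'')$ is a $(k+1)$-obstacle of volume at most $|A|-\eta'$. ∎

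## 6. Vanishing in a fixed degree

By definition, deleting volume less than $p_k$ creates no class that persists across scale $1$. We now exclude short-lived classes too, first by passing to links.

For a finite set $\sigma\subset\mathbb R^d$, put
$$\operatorname{Lk}_s(Z,\sigma)=\mathcal R\big((Z\cap N_s(\sigma))\setminus\sigma,\ s\big).$$

**Lemma 10.** Let $Z=\mathbb R^d\setminus A$, where $A$ is bounded Borel and $|A|<p_ks^d$. If $\operatorname{diam}\sigma\le s<t$ and $-1\le i\le k-\#\sigma$, then the map
$$\tilde H_i(\operatorname{Lk}_s(Z,\sigma))\to\tilde H_i(\operatorname{Lk}_t(Z,\sigma))$$
is zero.

*Proof.* Induct on $\#\sigma$, for all $A,s,t$ at once. First let $\sigma=\emptyset$. The case $i=-1$ is trivial. For $i\ge0$, rescale so that some $u\in(s,t)$ becomes $1$, and use $p_k\le p_i$.

Now let $\sigma=\tau\sqcup\{v\}$. Put $Z^+=Z\cup\{v\}$ and $Z^-=Z\setminus\{v\}$. Their complements have volume $|A|$. For $u\ge s$, the complex $\operatorname{Lk}_u(Z^+,\tau)$ is obtained from $\operatorname{Lk}_u(Z^-,\tau)$ by attaching a cone on $\operatorname{Lk}_u(Z,\sigma)$. This gives an exact sequence, natural in $u$:
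$$\tilde H_{i+1}(\operatorname{Lk}_u(Z^+,\tau))\to\tilde H_i(\operatorname{Lk}_u(Z,\sigma))\to\tilde H_i(\operatorname{Lk}_u(Z^-,\tau)).$$
Take a class in the middle group at scale $s$. By induction, its image on the right vanishes at scale $u=(s+t)/2$. At that scale it therefore lifts to the left. By induction again, the lift vanishes at scale $t$. ∎

**Proposition 11.** For $0\le v<p_k$, the following holds for all sufficiently small $\delta>0$. Assume that:

* $Z=\mathbb R^d\setminus A$, with $A$ bounded Borel and $|A|\le v$;
* $D$ is $\mathbb R^d$, or a ball whose boundary lies in $Z$;
* every point of $Z\cap D$ is within $\delta$ of a point of $Y\subset\mathbb R^d$;
* $X$ is a clique complex with $\mathcal R(Y,1-\delta)\subset X\subset\mathcal R(Y,1+\delta)$.

Then, for $0\le j\le k$, every $j$-cycle $z$ of $X$ whose vertices $y$ satisfy $B(y,1)\subset D$ bounds in $X$.

*Proof.* Choose $\xi\in(0,1/10)$ with
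$$v+(k+1)\omega_d\big((1+3\xi)^d-(1-4\xi)^d\big)<p_k(1-\xi)^d,\tag{7}$$
and let $\delta\le\xi/6$. Let $\Sigma$ be the complex generated by the simplices of $z$. For $\sigma\in\Sigma$, put $Z_\sigma=Z\cap D\cap N_{1-4\xi}(\sigma)$. Intersecting with $D$ has no effect unless $\sigma=\emptyset$.

*Claim.* If $1-\xi\le s<t\le1$ and $-1\le i\le k-\#\sigma$, then every $i$-cycle of $\mathcal R(Z_\sigma,s)$ bounds in $\mathcal R(Z_\sigma,t)$.

For $\sigma=\emptyset$, fill the cycle using Lemma 10, and apply nearest-point projection to $D$. This projection is $1$-Lipschitz and retracts $Z$ onto $Z\cap D$.

For $\sigma\ne\emptyset$, shrink $\sigma$ with ratio $1-2\xi$ about one of its vertices. Translate it slightly to avoid the vertices of the given cycle. The result $\sigma'$ has diameter at most $1-\xi$, and each point has moved by less than $3\xi$. Hence
$$N_{1-4\xi}(\sigma)\subset N_s(\sigma')\subset N_t(\sigma')\subset N_{1+3\xi}(\sigma).$$
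Obtain $Z'$ by deleting the shell $N_{1+3\xi}(\sigma)\setminus N_{1-4\xi}(\sigma)$ from $Z$. This shell lies in a union of at most $k+1$ annuli. By (7), Lemma 10 applies to $Z'$ and $\sigma'$. Since $Z'\cap N_s(\sigma')=Z'\cap N_t(\sigma')=Z_\sigma$, the claim follows.

Now let $\mathcal J_s$ be the complex with faces $\sigma\sqcup\tau$, where $\sigma\in\Sigma$ and $\tau\in\mathcal R(Z_\sigma,s)$. The two vertex sets are treated as disjoint. This is a complex because $Z_\sigma$ grows as $\sigma$ shrinks.

Write a $j$-cycle of $\mathcal J_s$ as a sum of joins $\sum_\sigma\sigma*a_\sigma$, where $a_\sigma$ has degree $j-\#\sigma$. Let $m$ be the largest size of a face $\sigma$ with $a_\sigma\ne0$. For $\#\sigma=m$, the chain $a_\sigma$ is a cycle. By the claim, $a_\sigma=\partial b_\sigma$ at any slightly larger scale. Subtracting the boundaries $(-1)^m\partial(\sigma*b_\sigma)$ removes all terms with $\#\sigma=m$ and introduces only terms with smaller $\sigma$.

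Start with $z$ at scale $1-\xi$, and repeat this step for $m=j+1,j,\dots,0$, using small increases of scale. It follows that $z$ bounds in $\mathcal J_{1-\xi/2}$.

Finally, fix the vertices of $\Sigma$, and move each point of $Z\cap D$ by at most $\delta$ to a point of $Y$. Both $1-\xi/2+2\delta$ and $1-4\xi+\delta$ are at most $1-\delta$. Since $X$ is a clique complex, this defines a simplicial map $\mathcal J_{1-\xi/2}\to X$ fixing $z$. ∎

Taking $D=\mathbb R^d$, $Y=Z$ and $X=\mathcal R(Z,1)$ gives $c_k\ge p_k$. Thus
$$c_k=p_k.\tag{8}$$

*Proof of Theorem 2.* Everything except the planar bound on $c_1$ follows from (3), (4), (8) and Proposition 9.

For that bound, let $A$ be the open disc of radius $a>1/\sqrt3$ about $0$. Each point in the convex hull of a finite set is within the set's circumradius of one of its points. By Jung's theorem, the convex hull of a simplex of $\mathcal R(\mathbb R^2\setminus A,1)$ therefore avoids $0$. So linear extension maps this complex to $\mathbb R^2\setminus\{0\}$. It sends a fine polygon around $A$ to a generator of $H_1$. Hence $c_1\le\pi a^2$, and we let $a\downarrow1/\sqrt3$. ∎

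*Proof of Theorem 1.* Part 2 follows from (8) and Proposition 7.

For part 1, choose $v<c_k$ close to $c_k$, and then a small $\delta$ as in Proposition 11. Put $\eta=\delta/3$. We may assume that
$$(1+\eta)^{-d}(1+\varepsilon)v/c_k\ge1+\varepsilon/2.$$
Let $L$ be a large constant, chosen below. Fix a small $r$ with $nr^d\ge(1+\varepsilon)C_k\log n$.

*Step 1: empty regions are small.* Take charts centred at the $O(r^{-d})=O(n)$ points of a maximal $r$-separated set. In each chart, consider the closed grid cubes of diameter $\delta$ contained in $B(0,L)$. Call a cube *empty* if its image misses $Y_n$.

There are boundedly many families of cubes in a chart. A family of total volume greater than $v$ is entirely empty with probability at most $n^{-1-\varepsilon/2}$. So, with probability $1-O(n^{-\varepsilon/2})$, the union $A$ of the empty cubes has volume at most $v$ in every chart.

We show that this event gives the conclusion for $X=\mathcal R(Y_n,r')$, for all $r'\in[r,(1+\eta)r]$. A union bound over $O(\log n)$ intervals then completes the proof.

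*Step 2: local cycles have local fillings.* In any chart, the set $\{|x|:x\in A\}$ has measure at most $\ell=\delta v(\sqrt d/\delta)^d$, which is independent of $L$. Put $C=2\ell+15$ and assume $L\ge C$. We claim that $X$ has the following property.

> **(F)** Its vertices are $Cr$-dense in $M$. For $0\le j\le k$ and $1\le R\le L/C$, every $j$-cycle with vertices in a ball of radius $Rr$ bounds a chain with vertices in the concentric ball of radius $CRr$.

Use a chart centred within $r$ of the ball's centre. The cycle pulls back into $B(0,4R)$. For some $R'\in[4R+1,4R+\ell+2]$, the sphere of radius $R'$ misses $A$.

Put $D=B(0,R')$, and let $Y$ be the pulled-back sample in $B(0,R'+1)$. Every point of $D\setminus A$ lies in a nonempty cube, so it is within $\delta$ of $Y$. The pulled-back clique complex on $Y$ lies between $\mathcal R(Y,1-\delta)$ and $\mathcal R(Y,1+\delta)$. Proposition 11 gives the required filling. Density follows by taking $R=1$, since $Y$ is nonempty.

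*Step 3: from local to global.* Let $T$ be a triangulation of $M$ with simplices of diameter at most $r$. For small $r$, it also satisfies (F), because small geodesic balls are contractible.

We apply the standard acyclic carrier construction. Send each vertex of $X$ to a nearby vertex of $T$. Then, by induction on dimension, use (F) to fill the image of each simplex's boundary. This gives an augmentation-preserving chain map $\phi:C_*(X)\to C_*(T)$ in degrees at most $k+1$. Construct $\psi$ in the opposite direction in the same way.

For a simplex $\sigma$ of $X$ of dimension at most $k$, use (F) inductively to choose a local filling $h(\sigma)$ of the cycle
$$\psi\phi(\sigma)-\sigma-h(\partial\sigma).$$
Do the same for $\phi\psi$ on $T$.

Every chain in these constructions lies within $C'r$ of its original simplex, where $C'$ depends only on $C$ and $k$. All the fillings are therefore available if $L$ is large enough in terms of $C$ and $k$, and $r_0$ is then small enough. The chain homotopies show that $\phi$ and $\psi$ induce inverse isomorphisms in degrees at most $k$. Hence $H_k(X)\cong H_k(T)=H_k(M)$. ∎
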